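\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}

\def\a{\alpha}
\def\lam{\lambda}
\def\s{\sigma}
\def\PP{\mathcal{P}}

\title{A Chv\'atal--Erd\H{o}s theorem for digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a digraph in which every set of $a+1$ vertices spans an arc. We show that if $D$ is strongly $Ca^3$-connected, for an absolute constant $C$, then $D$ has a directed Hamilton cycle. This answers the question, going back to Jackson and Ordaz, of whether any connectivity depending only on $a$ is sufficient. Earlier results required every set of $a+1$ vertices to span a cycle of length two. With $O(m)$ additional connectivity the Hamilton cycle can be made to pass through $m$ prescribed disjoint arcs. If the cycle through these arcs need not be spanning, then connectivity $O(a+m)$ is enough.
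\end{abstract}

\section{Introduction}

Most sufficient conditions for Hamiltonicity ask for degrees which grow with the number of vertices. A well-known exception was found in 1972 by Chv\'atal and Erd\H{o}s~\cite{ChvatalErdos}: a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. We are concerned with the same problem for digraphs.

Our digraphs have no loops or parallel arcs, but may have cycles of length two. Paths and cycles are always directed. A digraph $D$ is {\em $k$-connected} if it has more than $k$ vertices and remains strongly connected whenever fewer than $k$ vertices are deleted. Its independence number $\a(D)$, often written $\a_0(D)$, is the largest size of a vertex set spanning no arc. Let $f_0(a)$ be the least $k$ such that every $k$-connected digraph with $\a(D)\le a$ has a Hamilton cycle, with $f_0(a)=\infty$ if there is no such $k$. Camion's theorem~\cite{Camion}, in its form for semicomplete digraphs, says that $f_0(1)=1$. Whether $f_0(a)$ is always finite was discussed by Jackson and Ordaz~\cite{JacksonOrdaz} in 1990, and is stated as an open question in the survey of K\"uhn and Osthus~\cite{KuhnOsthus}.

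A bound on $\a(D)$ is known to force weaker spanning structures. Gallai and Milgram~\cite{GallaiMilgram} showed that the vertices can be partitioned into at most $\a(D)$ paths. Bessy and Thomass\'e~\cite{BessyThomasse} showed that a strongly connected digraph is covered by $\a(D)$ cycles, which may overlap.

For Hamilton cycles, progress has been made under a stronger hypothesis. Let $\a_2(D)\ge \a(D)$ be the largest size of a vertex set spanning no cycle of length two, and define $f_2$ like $f_0$ with $\a_2$ in place of $\a$. Jackson~\cite{Jackson} proved in 1987 that $f_2(a)\le 2^a(a+2)!$. This year Ai and Shi~\cite{AiShi} obtained $f_2(a)\le 12000a^2$, and Li and Ning~\cite{LiNing} obtained a near-linear bound, in particular $f_2(a)=O_\varepsilon(a^{1+\varepsilon})$ for every $\varepsilon>0$. A bound on $\a_2$ provides an undirected graph of small independence number, formed by the cycles of length two, whose paths can be traversed both ways. These results say nothing about oriented graphs, where $\a_2$ is the number of vertices.

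We show that $f_0$ is finite, and in fact polynomially bounded.
\begin{theorem*}[Theorem~\ref{thm:main}, no prescribed arcs]
For every $a\ge 1$ we have $f_0(a)\le 4\cdot 10^5a^3$.
\end{theorem*}
We are not aware of an earlier finite bound on $f_0(a)$ for any $a\ge 2$. The complete bipartite digraph with parts of sizes $a-1$ and $a$ shows that $f_0(a)\ge a$. We do not determine the order of growth of $f_0$, and we do not improve the bound of~\cite{LiNing} on $f_2$. The constants have not been optimized.

Our full result lets us prescribe part of the cycle. An {\em $m$-matching} on $V=V(D)$ is a set of ordered pairs $M=\{x_1y_1,\dots,x_my_m\}$ on $2m$ distinct vertices. These need not be arcs of $D$, and we write $D+M$ for the digraph obtained by adding them.

\begin{theorem}\label{thm:main}
Let $a\ge 1$ and $m\ge 0$. Suppose $D$ is $(4\cdot 10^5a^3+200m)$-connected with $\a(D)\le a$. Then for any $m$-matching $M$, the digraph $D+M$ has a Hamilton cycle containing $M$.
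\end{theorem}

Taking $m=1$ gives a Hamilton path from any vertex to any other. Without the requirement that the cycle be spanning, we obtain a linear bound.

\begin{theorem}\label{thm:cycle}
Let $a,m\ge 1$. Suppose $D$ is $(100a+200m)$-connected with $\a(D)\le a$. Then for any $m$-matching $M$, the digraph $D+M$ has a cycle containing $M$.
\end{theorem}

With $M=\{t_1s_2,t_2s_1\}$ this gives disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$, for any four distinct vertices. Thomassen~\cite{Thomassen} showed that no amount of connectivity guarantees such paths in general, so the dependence on $a$ cannot be removed.

\section{Proof outline}\label{sec:outline}

Our use of alternating walks echoes Johansson's work on Hamilton cycles in weighted random graphs~\cite{Johansson}. There, a path is not closed up by a single edge. Instead an alternating walk is sent out from each of its ends, the walks are run until their endpoints have spread over large sets, and they are then joined into one booster with many edges. We work in a deterministic, directed setting. We cover $D$ by few paths, move their endpoints along alternating walks until they leave a small exceptional set, and join the new endpoints by alternating paths which were set aside in advance. In~\cite{Johansson} the walks spread out because of an eigenvalue condition. Here they do so because the exceptional vertices are arranged in boundedly many levels, and each step can be made to go up a level.

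Exchanging arcs along alternating walks in a digraph tends to split off cycles. We allow this to happen, but make sure that every cycle meets a fixed small structure, called a network, which merges all cycles that meet it.

From the work of K\"uhn, Lapinskas, Osthus and Patel~\cite{KLOP} on tournaments we take the idea of combining the Gallai--Milgram theorem with small sets which dominate all but a few vertices, those few having large degree. Setting aside a system of switches in order to merge cycles is in the spirit of the sorting networks used in~\cite{DMMPS}.

Throughout, $D$ is a $k$-connected digraph on $V$ with $\a(D)\le a$. We write $N^+(v)$, $N^-(v)$ for the out- and in-neighbourhood of $v$, and $d^+(v),d^-(v)\ge k$ for their sizes. Our assumptions are unaffected by reversing all arcs, so each statement below has a reversed version.

\subsection{Networks}\label{sec:networkdef}

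A {\em switch} consists of four distinct vertices $u,u',v,v'$ and all four arcs from $\{u,u'\}$ to $\{v,v'\}$. We call $u,u'$ its {\em tails} and $v,v'$ its {\em heads}. A {\em part} is a switch in $D$ or a single arc of $D$.

\begin{definition}
A {\em network} $N$ is a nonempty vertex set $V(N)$ with a collection of parts on it, such that
\begin{enumerate}[(a)]
\item no vertex is a tail of two parts, and no vertex is a head of two parts,
\item the arcs of the parts form a connected graph on $V(N)$ when directions are ignored.
\end{enumerate}
A {\em setting} of $N$ consists of all its single arcs, together with one of the two perfect matchings of each of its switches.
\end{definition}

\begin{lemma}\label{lem:merge}
Let $F$ be a union of disjoint cycles in $D+M$. Suppose $F$ contains a setting of a network $N$, and every cycle of $F$ meets $V(N)$. Then $F$ can be turned into a single cycle on $V(F)$ by changing the setting.
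\end{lemma}
\begin{proof}
Changing the setting preserves all in- and out-degrees, and does not create a cycle avoiding $V(N)$. Choose a setting which minimizes the number of cycles. If the two chosen arcs of a switch lay on different cycles, then passing to its other matching would merge these cycles. So the vertices of each part lie on one cycle. By (b), all of $V(N)$ lies on one cycle, and there is no other.
\end{proof}

The following is proved in Section~\ref{sec:network}.

\begin{proposition}\label{prop:network}
Let $Z^+,Z^-\subseteq V$ be disjoint, let $z=|Z^+|+|Z^-|$, and suppose $k\ge 100(a+z)$. Then there is a network $N$ with $|V(N)|\le 33(a+z)$, in which each vertex of $Z^+$ is a tail but not a head, and each vertex of $Z^-$ is a head but not a tail.
\end{proposition}

We will always have $|Z^+|=|Z^-|>0$. Let $S$ be the set of vertices in $V(N)\setminus Z^-$ which are not tails, and $T$ the set of vertices in $V(N)\setminus Z^+$ which are not heads. Every vertex of $N$ lies in a part, so $S,T,Z^+,Z^-$ are disjoint. A network has as many heads as tails, so $|S|=|T|$. Deleting $V(N)\setminus(S\cup T)$ from $D$ leaves an $|S|$-connected digraph, and by Menger's theorem
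\begin{equation}\label{eq:linkage}
\text{there are $|S|$ disjoint paths from $S$ to $T$ with no inner vertex in $V(N)$.}
\end{equation}
We have no control over which vertex of $S$ is joined to which vertex of $T$. Because of Lemma~\ref{lem:merge}, none is needed.

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Apply Proposition~\ref{prop:network} with $Z^-=\{x_1,\dots,x_m\}$ and $Z^+=\{y_1,\dots,y_m\}$. The arcs of $M$, any setting of $N$, and the paths in~\eqref{eq:linkage} together form a union of disjoint cycles, each meeting $V(N)$. Now apply Lemma~\ref{lem:merge}.
\end{proof}

\subsection{Selectors}

The alternating paths that we set aside are stored in the following form.

\begin{definition}
An {\em out-selector} is a pair $(X,Y)$ of disjoint vertex sets with $|X|=|Y|+1$, such that for every $x\in X$ there is a perfect matching of arcs of $D$ from $X\setminus\{x\}$ to $Y$. An {\em in-selector} is defined in the same way, with arcs from $Y$ to $X\setminus\{x\}$.
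\end{definition}

So an out-selector can release any one vertex of $X$, to send an arc elsewhere. The next statement is proved in Section~\ref{sec:selectors}.

\begin{proposition}\label{prop:selector}
Let $\emptyset\ne B\subseteq U\subseteq V$, and suppose $k\ge |U|+40(a+|B|)$. Then there is an out-selector $(X,Y)$ with $B\subseteq X$, $(X\cup Y)\cap U=B$ and $|X\cup Y|\le 6(a+|B|)$.
\end{proposition}

\subsection{Gradings and covers}

A set of bounded size cannot be expected to dominate $D$. We keep track of the undominated vertices as follows.

\begin{definition}
An {\em in-grading} of $H\subseteq V$ is a function $\lam: H\to\{1,2,\dots\}\cup\{\infty\}$ such that
\begin{enumerate}[(a)]
\item $\lam$ takes at most $4a$ finite values,
\item $d^-(v)\ge \lam(v)$ whenever $\lam(v)$ is finite,
\item $\sum_{v\in H}1/\lam(v)\le 1/4$.
\end{enumerate}
An {\em out-grading} is defined in the same way, with $d^+$ in place of $d^-$.
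\end{definition}

The restriction of a grading to a subset is again a grading. By (c), any grading satisfies
\begin{equation}\label{eq:few}
|\{v\in H:\lam(v)\le t\}|\le t/4\quad\text{for all finite $t>0$}.
\end{equation}
Let $Q=20a^2$. In Section~\ref{sec:domination} we prove the following.

\begin{lemma}\label{lem:domination}
For any $U\subseteq V$ there are disjoint sets $B_1,\dots,B_Q\subseteq V\setminus U$ of size at most $11a$, and an in-grading $\lam$ of $V\setminus(U\cup B_1\cup\dots\cup B_Q)$, such that every $v$ with $\lam(v)=\infty$ has an in-neighbour in $B_i$ for more than $3Q/4$ indices $i$.
\end{lemma}

Suppose $W\subseteq V$, let $H=V\setminus W$, and let $S,T\subseteq W$ be disjoint sets of equal size. An {\em $(S,T)$-cover} of $H$ is a partition of $H\cup S\cup T$ into paths of $D$, in which each vertex of $S$ is the first vertex of a path with at least one arc, and each vertex of $T$ is the last vertex of a path with at least one arc. Paths inside $H$ may be single vertices. A vertex of $H$ is a {\em loose start} if it is first on its path, and a {\em loose end} if it is last. There are equally many loose starts and loose ends.

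The next lemma, proved in Section~\ref{sec:moving}, is where the endpoints are moved along alternating walks.

\begin{lemma}\label{lem:cover}
With $W,H,S,T$ as above, suppose $k>3|W|+2$, and that there are $|S|$ disjoint paths from $S$ to $T$ with all inner vertices in $H$. Let $\lam^-$ be an in-grading and $\lam^+$ an out-grading of $H$. Then there is an $(S,T)$-cover of $H$ with at most $9a^2$ loose starts, in which $\lam^-(v)=\infty$ for every loose start $v$ and $\lam^+(u)=\infty$ for every loose end $u$.
\end{lemma}

It is important that the bound $9a^2$ does not depend on $|S|$. The network, and with it $S$, will be built around the selectors, and the number of selectors has to exceed the number of loose starts.

\subsection{The high-level argument}

We now deduce Theorem~\ref{thm:main}. Let $k=4\cdot10^5a^3+200m$.

{\bf Dominating sets.} Apply Lemma~\ref{lem:domination} with $U=V(M)$, to get sets $B_1,\dots,B_Q$ and an in-grading $\lam^-$. Apply its reversed version with $U=V(M)\cup B_1\cup\dots\cup B_Q$, to get sets $B_1',\dots,B_Q'$ and an out-grading $\lam^+$. Greedily choose disjoint arcs $b_ib_i'$, $1\le i\le Q$, avoiding $V(M)$ and all these sets.

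{\bf Selectors.} Apply Proposition~\ref{prop:selector} and its reversed version $Q$ times each, always taking $U$ to be the set of all vertices chosen so far, including $V(M)$. We obtain out-selectors $(X_i,Y_i)$ and in-selectors $(X_i',Y_i')$ with
$$
B_i\cup\{b_i\}\subseteq X_i,\qquad B_i'\cup\{b_i'\}\subseteq X_i',
$$
disjoint from each other and from $V(M)$. Each has at most $6(a+12a)=78a$ vertices. In particular $|U|\le 156aQ+2m=3120a^3+2m$ throughout, so the proposition does apply.

{\bf The network.} Let
$$
Z^-=\{x_1,\dots,x_m\}\cup\bigcup_{i=1}^Q(X_i\cup Y_i'),\qquad
Z^+=\{y_1,\dots,y_m\}\cup\bigcup_{i=1}^Q(Y_i\cup X_i').
$$
Then $|Z^+|=|Z^-|$ and $z=|Z^+|+|Z^-|\le 3120a^3+2m$, so $k\ge 100(a+z)$. Let $N$ be given by Proposition~\ref{prop:network}, and define $S,T$ as in Section~\ref{sec:networkdef}.

{\bf The cover.} Let $W=V(N)$ and $H=V\setminus W$. Both gradings are defined on $H$, and $3|W|+2\le 99(a+z)+2<k$. By~\eqref{eq:linkage} we may apply Lemma~\ref{lem:cover}. Let $\PP$ be the resulting cover, and pair its loose starts with its loose ends arbitrarily.

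Consider a pair $(v,u)$, where $v$ is the loose start. Since $\lam^-(v)=\lam^+(u)=\infty$, there are more than $Q/2=10a^2$ indices $i$ such that $v$ has an in-neighbour in $B_i$ and $u$ has an out-neighbour in $B_i'$. There are at most $9a^2$ pairs, so we can assign to each pair such an index, with no index used twice.

{\bf Closing up.} For each $i$ we choose $c_i\in X_i$, $c_i'\in X_i'$ and a set of arcs $F_i$. If $i$ is assigned to $(v,u)$, choose $c_i$ and $c_i'$ so that $c_iv$ and $uc_i'$ are arcs, and put these two arcs in $F_i$. Otherwise let $c_i=b_i$, $c_i'=b_i'$, and put $b_ib_i'$ in $F_i$. In both cases add to $F_i$ a perfect matching from $X_i\setminus\{c_i\}$ to $Y_i$, and a perfect matching from $Y_i'$ to $X_i'\setminus\{c_i'\}$.

Let $F$ be the union of $\PP$, $M$, $F_1,\dots,F_Q$ and any setting of $N$. Every vertex has exactly one outgoing arc in $F$. For vertices of $V(N)\setminus(S\cup Z^-)$ it belongs to the setting. For vertices of $Z^-$ and for loose ends it belongs to $M$ or to some $F_i$. For the remaining vertices of $H\cup S$ it belongs to $\PP$. In the same way, every vertex has exactly one incoming arc. So $F$ is a union of disjoint cycles covering $V$.

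The arcs of $F$ inside $H$ all belong to $\PP$, which contains no cycle. Hence every cycle of $F$ meets $V(N)$, and Lemma~\ref{lem:merge} turns $F$ into a Hamilton cycle containing $M$. This proves Theorem~\ref{thm:main}, given Propositions~\ref{prop:network} and~\ref{prop:selector} and Lemmas~\ref{lem:domination} and~\ref{lem:cover}.

\section{Preliminaries}\label{sec:prelims}

Besides the theorems of Menger and K\H{o}nig, we need two standard consequences of $\a(D)\le a$. Their short proofs are given in Section~\ref{sec:prelimproofs}.

\subsection{Degrees in subsets}

Write $N^+[v]=N^+(v)\cup\{v\}$. For a weight function $w$, write $w(X)=\sum_{v\in X}w(v)$.

\begin{lemma}\label{lem:turan}
Let $\emptyset\ne X\subseteq V$ and $w:X\to(0,\infty)$. Then some $v\in X$ has $w(N^+[v]\cap X)\ge w(X)/(2a)$. In particular, if $|X|\ge 2a(j+1)$ then some vertex of $X$ has at least $j$ out-neighbours in $X$.
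\end{lemma}

\subsection{The Gallai--Milgram theorem}

We use the form of the theorem which keeps track of both ends of the paths; see e.g.~\cite{Bondy}.

\begin{lemma}\label{lem:GM}
Let $\PP$ be a family of disjoint paths in $D$. Then there is a family $\PP'$ of at most $a$ disjoint paths covering exactly the same vertices, such that every first vertex in $\PP'$ is a first vertex in $\PP$, and every last vertex in $\PP'$ is a last vertex in $\PP$.
\end{lemma}

\section{On alternating walks}\label{sec:walks}

\subsection{Moving the loose endpoints}\label{sec:moving}

We prove Lemma~\ref{lem:cover}. The {\em level} of a loose start $v$ is $\lam^-(v)$, and the level of a loose end $u$ is $\lam^+(u)$. A path consisting of one vertex is regarded as having two loose endpoints, each with its own level. Call a path of a cover {\em anchored} if it runs from $S$ to $T$, and {\em floating} if it lies inside $H$.

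Fix a finite $t$. An arc $uv$ of a cover is {\em high} if $u,v\in H$, $\lam^+(u)>t$ and $\lam^-(v)>t$. Otherwise it is {\em low}. Deleting a high arc gives another $(S,T)$-cover, and the two new loose endpoints have level greater than $t$. A path is {\em low} if it has no high arc.

The following is one step of an alternating walk.

\begin{lemma}\label{lem:step}
Suppose $P$ is a low path of an $(S,T)$-cover, whose first vertex $x$ is a loose start of level $t$. Then $x$ has an in-neighbour $y\in H\setminus V(P)$ which is either a loose end or the tail of a high arc.
\end{lemma}
\begin{proof}
We count the vertices that $y$ must avoid: those of $W$, the tails in $H$ of low arcs, and the last vertex of $P$. This accounts for all of $P$, since $P$ is low. A low arc $uv$ with $u\in H$ has $v\in T$, $\lam^+(u)\le t$ or $\lam^-(v)\le t$. By~\eqref{eq:few} there are at most $|T|+t/2$ such arcs. As $|T|\le |W|/2$, the number of vertices to avoid is at most
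$$
\frac32|W|+1+\frac t2<\frac k2+\frac t2\le d^-(x),
$$
where we used that $d^-(x)\ge k$ and $d^-(x)\ge\lam^-(x)=t$.
\end{proof}

Given such a $y$, we {\em attach} $P$ by adding the arc $yx$ and deleting the arc of the cover leaving $y$, if there is one. No cycle is formed, since $y\notin V(P)$, so the result is an $(S,T)$-cover. The vertex $x$ is no longer a loose start, no loose end is created, and if a loose start is created then its level exceeds $t$. Attaching $P$ decreases the number of anchored paths by at most one. If $P$ ends in $T$ it does not decrease that number at all: should $y$ lie on an anchored path, then the new path through $yx$ is anchored.

\begin{lemma}\label{lem:round}
Any $(S,T)$-cover can be transformed into one with no loose start of level $t$, in such a way that all new loose endpoints have level greater than $t$, and the number of anchored paths decreases by at most $a$. The same holds for loose ends of level $t$.
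\end{lemma}
\begin{proof}
By symmetry we only consider loose starts. We proceed in four steps.
\begin{enumerate}
\item On each path which begins with a loose start of level $t$, delete the first high arc, if there is one. Now every loose start of level $t$ begins a low path.
\item Apply Lemma~\ref{lem:GM} to the family of floating paths, so that at most $a$ floating paths remain. This creates no new loose endpoint. Now all but at most $a$ of the loose starts of level $t$ begin low paths which end in $T$.
\item Attach these low paths ending in $T$, one at a time. Such a path contains no loose end and no high arc, so it is unchanged until its turn comes.
\item At most $a$ loose starts of level $t$ remain. For each of them in turn, delete the first high arc of its current path, if there is one, and attach the low path that it now begins.
\end{enumerate}
Every loose endpoint created has level greater than $t$. The number of anchored paths can only decrease in Step 4, by at most one for each of the at most $a$ paths attached.
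\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Start with the cover formed by the $|S|$ given paths, all anchored, and the remaining vertices of $H$ as single-vertex paths. Go through the finite values $t$ of $\lam^-$ and $\lam^+$ in increasing order. Apply Lemma~\ref{lem:round} to loose starts if $t$ is a value of $\lam^-$, and to loose ends if $t$ is a value of $\lam^+$. A level which has been cleared is never occupied again, so in the end all loose endpoints have level $\infty$.

We have used Lemma~\ref{lem:round} at most $8a$ times, so at least $|S|-8a^2$ paths are anchored. Hence at most $8a^2$ paths run from a loose start to $T$. A final application of Lemma~\ref{lem:GM} leaves at most $a$ floating paths, and then there are at most $8a^2+a\le 9a^2$ loose starts.
\end{proof}

\subsection{Zigzags and selectors}\label{sec:selectors}

We prove Proposition~\ref{prop:selector}. A {\em zigzag of length $j$} from $x_0$ to $x_j$ is a sequence of distinct vertices with arcs
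$$
x_0\to y_1\leftarrow x_1\to y_2\leftarrow\dots\to y_j\leftarrow x_j.
$$
Read backwards, it is a zigzag from $x_j$ to $x_0$.

Suppose $(X,Y)$ is an out-selector, $x_0\in X$, and the other vertices of the zigzag lie outside $X\cup Y$. Then adding $x_1,\dots,x_j$ to $X$ and $y_1,\dots,y_j$ to $Y$ gives an out-selector. It is enough to check this for $j=1$. To release $x\in X$, add $x_1y_1$ to a matching which releases $x$ in $(X,Y)$. To release $x_1$, add $x_0y_1$ to a matching which releases $x_0$.

\begin{proof}[Proof of Proposition~\ref{prop:selector}]
Start with $X=\{b_0\}$ for some $b_0\in B$, and $Y=\emptyset$. While $B\not\subseteq X$ we add a zigzag of length at most $3$, and so at most six vertices. Call a vertex {\em free} if it is not in $U\cup X\cup Y$. As long as at most $a+|B|$ zigzags have been added, at most $|U|+6(a+|B|)$ vertices are not free. The free vertices then induce a $30a$-connected digraph, and every vertex has at least $30a$ free in-neighbours and $30a$ free out-neighbours.

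Let $R$ be the set of free vertices which can be reached from $X$ by a zigzag of length at most $2$ whose inner vertices are free. Let $R'$ be the set of the other free vertices. If $y$ is a free out-neighbour of $b_0$, then all free in-neighbours of $y$ are in $R$. So $|R|\ge 30a$. We choose a set $J\subseteq R$ of size $10a$, and an in-neighbour $p(q)$ of each $q\in J$, as follows.

{\bf Case 1: $|R'|\ge 10a$.} Deleting fewer than $10a$ vertices cannot destroy all arcs from $R'$ to $R$. By K\H{o}nig's theorem there are $10a$ disjoint such arcs. Let $J$ be the set of their heads, and $p(q)$ the tail of the arc ending at $q$.

{\bf Case 2: $|R'|<10a$.} Take any $b\in B\setminus X$. Let $J$ consist of $10a$ out-neighbours of $b$ in $R$, and let $p(q)=b$ for all $q\in J$.

By Lemma~\ref{lem:turan}, some $q\in J$ has four out-neighbours in $J$. Take a zigzag which shows that $q\in R$. It has at most three inner vertices, all free. In either case, one of the four out-neighbours $q'$ is such that neither $q'$ nor $p(q')$ is on this zigzag. Extend the zigzag by $q\to q'\leftarrow p(q')$, and add it to the selector. In Case 2 this adds exactly one vertex of $U$, namely $b$, which goes into $X$. In Case 1 it adds no vertex of $U$, and we call $p(q')$ a {\em pioneer}.

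Case 2 occurs at most $|B|-1$ times. Suppose that we have just added an $(a+1)$-th pioneer, and let $p_1,\dots,p_{a+1}$ be the pioneers. Any $a+1$ vertices span an arc, so we can greedily choose disjoint arcs $w_iz_i$ such that $w_i$ and $z_i$ are free out-neighbours of $p_i$. There is also an arc $w_iw_j$ for some $i\ne j$. Then
$$
p_i\to z_i\leftarrow w_i\to w_j\leftarrow p_j
$$
is a zigzag of length $2$ whose inner vertices have been free throughout. When the later of $p_i,p_j$ was chosen, the earlier one was in $X$. So the later one was in $R$, although it was chosen from $R'$, a contradiction.

The process therefore ends after at most $a+|B|-1$ zigzags, with $B\subseteq X$ and $|X\cup Y|\le 6(a+|B|)$.
\end{proof}

\section{Growing a network}\label{sec:network}

In this section we prove Proposition~\ref{prop:network}. As for selectors, we keep adding vertices which are far from what has been built, and the independence number limits how often this can happen. The new difficulty is that a vertex can only be a tail once and a head once, so attaching something to a network uses up the place where it is attached. We make up for this by creating two new places each time.

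\subsection{Ports and connectors}

Each vertex $v$ has two {\em ports} $v^+$ and $v^-$. A part {\em occupies} $v^+$ if $v$ is one of its tails, and $v^-$ if $v$ is one of its heads. So in a network no port is occupied twice. Two networks which share a vertex, and occupy no common port, have a union which is a network.

Let $\s\in\{+,-\}$. A {\em switch at $v^\s$} is a switch which occupies $v^\s,w^\s,x^{-\s},y^{-\s}$ for some $w,x,y\in N^\s(v)$. We call $w$ its {\em partner} and $x,y$ its {\em tips}. By Lemma~\ref{lem:turan} or its reverse, any $6a$ vertices of $N^\s(v)$ include distinct $w,x,y$ with $x,y\in N^\s(w)$. Therefore
\begin{equation}\label{eq:switch}
\text{if $|W|\le k-6a$, there is a switch at any port with partner and tips outside $W$.}
\end{equation}

For $u\ne v$, a {\em connector} between $u^\s$ and $v^\tau$ is a network which occupies these two ports, and occupies neither $u^{-\s}$ nor $v^{-\tau}$. Its vertices other than $u,v$ are {\em inner}.

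\begin{lemma}\label{lem:connector}
Suppose $|W|\le k-9a$. Among any $a+1$ ports of distinct vertices of $W$, some two have a connector with at most six inner vertices, all outside $W$.
\end{lemma}
\begin{proof}
By~\eqref{eq:switch} we can choose disjoint switches at the $a+1$ ports, with partners and tips outside $W$. A port $v^\s$ can be connected to either port of its partner $w$. Indeed, the switch is a connector between $v^\s$ and $w^\s$, and since $w\in N^\s(v)$, a single arc is a connector between $v^\s$ and $w^{-\s}$.

Some two partners are joined by an arc $ww'$. Connect the port with partner $w$ to $w^-$, connect the port with partner $w'$ to $(w')^+$, and add the arc $ww'$.
\end{proof}

\subsection{The construction}

We maintain a network $N$, a set $W\supseteq V(N)\cup Z^+\cup Z^-$, and a nonempty set of {\em active} ports. The active ports are unoccupied, belong to distinct vertices of $V(N)\setminus(Z^+\cup Z^-)$, and are partitioned into {\em groups} of size one or two. A port stops being active when it becomes occupied. Vertices outside $W$ are {\em free}, and $W$ only grows. We preserve the following property.
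\begin{enumerate}
\item[($*$)] No two active ports in different groups have a connector with at most six inner vertices, all free.
\end{enumerate}
Initially $N$ is a single vertex $v\notin Z^+\cup Z^-$, the only active port is $v^+$, and $W=Z^+\cup Z^-\cup\{v\}$. We will check at the end that $|W|\le 33(a+z)$ throughout. As $k\ge 100(a+z)$, the free vertices then induce a strongly connected digraph, and \eqref{eq:switch} and Lemma~\ref{lem:connector} are available whenever we use them. In particular, ($*$) implies that there are at most $a$ groups, and so at most $2a$ active ports.

Call a port of a free vertex {\em near} if, for every set $X$ of at most two vertices, there is a connector between it and some active port with at most nine inner vertices, all free and outside $X$. Near ports exist: if $u^\s$ is active and $v\in N^\s(u)$ is free, then $v^{-\s}$ is near. While some vertex of $Z^+\cup Z^-$ is not in $N$, we perform one of two steps.

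{\bf Growth step.} Suppose some port of a free vertex is not near. We first find such a port $q^\s$, and extend $N$ so that $q^{-\s}$ is occupied while $q^\s$ is not.

If some free vertex $q$ has exactly one near port, call that port $q^{-\s}$, and add a connector between it and an active port, as in the definition of nearness. Otherwise each free vertex has either two near ports or none, and both kinds occur. By strong connectivity there is an arc $pq$ from a vertex of the first kind to one of the second. Add a connector between $p^-$ and an active port, as in the definition with $X=\{q\}$, add the arc $pq$, and let $\s=+$. In both cases we have used at most $11$ free vertices and exactly one active port.

Let $X_q$ be a set of at most two vertices which shows that $q^\s$ was not near at the beginning of the step. Add to $W$ the set $X_q$ and all vertices just used. Now add to $N$ a switch at $q^\s$ with free partner $w$ and free tips $x,y$, and put $w,x,y$ in $W$. Make $\{x^\s,y^\s\}$ a new group of active ports.

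We check ($*$). It still holds for pairs of old ports, since $W$ has grown. Suppose $x^\s$ has a connector to an old active port with at most six inner vertices, all free. Its union with the new switch is a connector between $q^\s$ and that port, with at most nine inner vertices. These are outside $X_q$, and were free at the beginning of the step. This contradicts the choice of $X_q$. The same applies to $y^\s$.

A growth step increases the number of active ports by one, and $|W|$ by at most $11+2+3=16$.

{\bf Attachment step.} Suppose all ports of free vertices are near. Pick $\s$ and a vertex $v\in Z^\s\setminus V(N)$. Take a switch at $v^\s$ with free partner $w$ and free tips $x,y$. Since $x^\s$ is near, it has a connector to an active port with at most nine inner vertices, all free and outside $\{w,y\}$. Add the switch and the connector to $N$, and their vertices to $W$. If no active port is left, make $y^\s$ active. Property ($*$) is preserved. The port $v^\s$ is now occupied, and $v^{-\s}$ never will be, since it is not active and $v$ is not free.

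An attachment step decreases the number of active ports by at most one, and increases $|W|$ by at most $12$.

{\bf Counting.} There are at most $z$ attachment steps. After $g$ growth steps there are thus at least $1+g-z$ active ports. As long as $g\le 2a+z$, we have
$$
|W|\le z+1+16(2a+z)+12z\le 33(a+z).
$$
So there are at most $2a$ active ports, which shows that $g$ never reaches $2a+z$. The construction therefore ends, with $Z^+\cup Z^-\subseteq V(N)$ and $|V(N)|\le|W|\le 33(a+z)$. This proves Proposition~\ref{prop:network}.

\section{Almost dominating sets}\label{sec:domination}

We prove Lemma~\ref{lem:domination}. Say that a set {\em misses} $v$ if it contains neither $v$ nor an in-neighbour of $v$. Each $B_i$ will be a union $K_i\cup J_i$. The sets $K_i$ sort the frequently missed vertices into few levels, and the sets $J_i$ thin these levels out.

\subsection{Few levels}

For $i=1,\dots,Q$ we construct $K_i$ greedily, starting with $R=V\setminus(U\cup K_1\cup\dots\cup K_{i-1})$. While $R\ne\emptyset$, choose $z\in R$ whose in-degree in $D$ is smallest, put $z$ in $K_i$, and remove from $R$ the vertex $z$ and all its in- and out-neighbours. Each $K_i$ is independent, so $|K_i|\le a$.

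List $K=K_1\cup\dots\cup K_Q$ as $z_1,z_2,\dots$ in order of nondecreasing in-degree. Let $E$ be the set of vertices outside $U\cup K$ which are missed by at least $Q/4$ of the sets $K_i$.

Suppose $K_i$ misses $v\in E$. In the construction of $K_i$, the vertex $v$ was removed from $R$ as a neighbour of some $z\in K_i$. Then $v\in N^-(z)$ and $d^-(z)\le d^-(v)$. So there are at least $Q/4$ indices $j$ with
$$
v\in N^-(z_j)\quad\text{and}\quad d^-(z_j)\le d^-(v).
$$
Between the smallest and the largest of them, inclusive, lies a multiple $\ell$ of the integer $Q/4$. Define $\mu(v)=d^-(z_\ell)$. Then $\mu(v)\le d^-(v)$, and since $|K|\le aQ$, the function $\mu$ takes at most $4a$ values on $E$. Moreover, each $v\in E$ lies in $N^-(z)$ for some $z\in K$ with $d^-(z)\le\mu(v)$. It follows that
\begin{equation}\label{eq:initialweight}
\sum_{v\in E}\frac1{\mu(v)}\le\sum_{z\in K}\ \sum_{v\in N^-(z)}\frac1{d^-(z)}=|K|\le aQ.
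\end{equation}

\subsection{Thinning the levels}

We use the standard device of repeated reweighting. Let $E_0=E$, and give each $v\in E$ the weight $1/\mu(v)$. For $i=1,\dots,Q$ do the following.

Choose $J_i\subseteq E_{i-1}$ one vertex at a time, by applying Lemma~\ref{lem:turan} to the set of vertices of $E_{i-1}$ that $J_i$ still misses. Stop after $10a$ vertices, or when no vertex is missed. The vertices of $E_{i-1}$ missed by $J_i$ then carry at most a fraction
$$
\left(1-\frac1{2a}\right)^{10a}\le e^{-5}<\frac1{100}
$$
of the weight of $E_{i-1}$. Multiply their weights by $81$, and let $E_i=E_{i-1}\setminus J_i$.

In each round the total weight grows by a factor of at most $1.8$. Let $E^*$ be the set of vertices in $E_Q$ which are missed by at least $Q/4$ of the sets $J_i$. Each of them has had its weight multiplied by at least $81^{Q/4}=3^Q$. By~\eqref{eq:initialweight}, and since $Q=20a^2$,
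$$
\sum_{v\in E^*}\frac1{\mu(v)}\le aQ\left(\frac{1.8}{3}\right)^Q\le Q^2\,(0.6)^Q\le\frac14.
$$

Let $B_i=K_i\cup J_i$. These sets are disjoint, avoid $U$, and have size at most $11a$. For $v\notin U\cup B_1\cup\dots\cup B_Q$, let $\lam(v)=\mu(v)$ if $v\in E^*$ and $\lam(v)=\infty$ otherwise. Then $\lam$ is an in-grading. If $\lam(v)=\infty$, then either fewer than $Q/4$ of the $K_i$ miss $v$, or fewer than $Q/4$ of the $J_i$ do. In both cases $v$ has an in-neighbour in $B_i$ for more than $3Q/4$ indices $i$. This proves Lemma~\ref{lem:domination}.

\section{Proofs for Section~\ref{sec:prelims}}\label{sec:prelimproofs}

\subsection{Degrees in subsets}

\begin{proof}[Proof of Lemma~\ref{lem:turan}]
Let $G$ be the undirected graph on $X$ in which two vertices are adjacent if $D$ has an arc between them. The Motzkin--Straus theorem~\cite{MotzkinStraus}, applied to the complement of $G$, states that if $G$ has independence number at most $a$ then
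$$
\sum_{v\in X}w(v)^2+2\sum_{\{u,v\}\in E(G)}w(u)w(v)\ge\frac{w(X)^2}{a}.
$$
The left-hand side is at most $2\sum_{v\in X}w(v)\,w(N^+[v]\cap X)$, and the first claim follows by averaging. The second is the case $w\equiv1$.
\end{proof}

\subsection{The Gallai--Milgram theorem}

\begin{proof}[Proof of Lemma~\ref{lem:GM}]
It is enough to show that if $|\PP|>a$, then the number of paths can be reduced by exactly one without creating a new first or last vertex. We use induction on the number of vertices covered.

There is an arc $uv$ between the last vertices of two paths. If $v$ forms a path by itself, append it to the path ending at $u$. Otherwise let $v'$ be the predecessor of $v$, delete $v$, and apply the induction hypothesis. Exactly one last vertex is lost, so at least one of $u,v'$ is still a last vertex. If $v'$ is, append $v$ after $v'$. If not, append $v$ after $u$.
\end{proof}

\end{document}
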